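\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{xpar}[theorem]{}
\renewcommand{\labelenumi}{{\upshape(\roman{enumi})}}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\FEt}{F\acute{E}t}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\stX}{\mathscr{X}}
\newcommand{\stY}{\mathscr{Y}}
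\newcommand{\stV}{\mathscr{V}}
\newcommand{\stP}{\mathscr{P}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\rr}{\rightrightarrows}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\Kbar}{\overline{K}}

\begin{document}

\title[Flat quotients in rigid geometry]{Existence of flat quotients\\ in rigid analytic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every flat groupoid of rigid analytic spaces with finite diagonal has a geometric and categorical quotient, and that this quotient is a separated rigid space. The ground field is an arbitrary complete non-archimedean field. This gives rigid analytic versions of Artin's theorem on flat equivalence relations and of the Keel--Mori theorem, and proves a conjecture of Mikami. It follows that the homogeneous spaces $G/H$ of rigid analytic groups exist and that flat descent is effective for separated rigid spaces.
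\end{abstract}

\maketitle

\section*{Introduction}

Many quotient constructions in algebraic geometry rest on two theorems. Artin showed that an equivalence relation that is flat and of finite presentation has a quotient in the category of algebraic spaces \cite[Cor.~6.3]{Art74}. Keel and Mori showed that a flat groupoid with finite stabilizer has a geometric and categorical quotient \cite{KM97}; see \cite{Con05,Ryd13} for versions without noetherian hypotheses. The usual proofs start by cutting the orbits down to dimension zero with slices through closed points.

In rigid analytic geometry, the general existence theorems known so far concern groupoids whose orbits already have dimension zero. Invariants of finite groups acting on affinoids are treated in \cite[6.3.3]{BGR84}, and global quotients by finite groups were constructed by Hansen \cite{Han16} and Zavyalov \cite{Zav24}. Conrad and Temkin constructed the quotient of a Berkovich space by an \'etale equivalence relation with closed diagonal \cite[Thm.~1.2.2]{CT09}. They pointed out that this does not cover the weaker notion of \'etale morphism used in rigid geometry. Separated \'etale quotients of adic spaces were later treated by Warner \cite{War17}, cf.\ \cite[\S1]{AY24}.

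Smooth groupoids have become important through the stacks of $(\varphi,\Gamma)$-modules of Emerton, Gee and Hellmann \cite{EGH}, and here the algebraic picture breaks down. Neighborhoods of all the classical points need not cover a rigid space, so slices through classical points do not suffice. Mikami observed that the quotient of the unit disc by translations from a smaller disc is a sheaf that has a smooth presentation but no \'etale presentation \cite[Ex.~D.1]{Mik26}. Mikami also conjectured that every \emph{separated} sheaf with a smooth presentation is a rigid space \cite[Conj.~D.3]{Mik26}.

We prove this conjecture as a special case of the following result (Theorem~\ref{T:main} and Remark~\ref{R:groupoid-form}). Throughout, $K$ is a complete non-archimedean field of any characteristic.

\begin{theorem*}
Let $s,t\colon R\rr U$ be a groupoid of rigid spaces over $K$. Assume that $s$ and $t$ are flat and that $j=(s,t)\colon R\to U\times U$ is finite. Then there are a separated rigid space $X$ and an invariant morphism $q\colon U\to X$ such that:
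\begin{enumerate}
\item $q$ is surjective and universally open, $R\to U\times_X U$ is finite and surjective, and $\sO_X=(q_*\sO_U)^R$;
\item $q$ is initial among invariant morphisms to rigid spaces, and remains so after any flat base change $X'\to X$; and
\item if $j$ is a closed immersion, then $q$ is flat and $R=U\times_X U$.
\end{enumerate}
\end{theorem*}

Note that the quotient is a rigid space, and not merely an analogue of an algebraic space. Besides Mikami's conjecture (Corollary~\ref{C:Mikami}), part (iii) gives the existence of $G/H$ for every closed subgroup $H$ of a rigid analytic group $G$ (Corollary~\ref{C:groups}). It also shows that separated morphisms of rigid spaces satisfy effective flat descent (Corollary~\ref{C:descent}), which is false for schemes.

In the language of stacks we also obtain a local description and a converse (Corollary~\ref{C:criterion}).

\begin{theorem*}
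A rigid stack $\stX$ has a coarse moduli space $\pi\colon\stX\to X$ such that $\Delta_\pi$ is finite if and only if $\stX$ is covered by open substacks with finite diagonal. In this case, \'etale-locally on $X$, the stack $\stX$ is the quotient of an affinoid by a finite flat groupoid.
\end{theorem*}

In contrast to the algebraic case, finite inertia is not sufficient (Example~\ref{E:disc}).

The proof has two main ingredients. The first is the construction of slices through arbitrary points, including those of higher rank. When $j$ is finite, the reduction of an orbit in a flat formal model is finite over a scalar extension of the reduction of $U$. It can therefore be cut transversally by equations defined over $K$, however large the residue field of the point is.

The second ingredient is a \emph{fixed-point reflecting} \'etale cover that makes a quasi-finite groupoid finite. Such covers go back to Deligne and were developed in \cite{Kol97,KM97}, where Keel and Mori obtain them from Hilbert schemes. As in Rydh's treatment \cite[\S6]{Ryd13}, we use the orbits of the stabilizer in the fibers of a quasi-finite presentation. In our situation these orbits form a \emph{finite} \'etale cover of the germ of the stack at a point. The resulting factorization of the presentation is similar to Ducros's version of Zariski's main theorem \cite{Duc07}. Taking a Galois closure then leaves us with a free action of a finite group on a separated space, as in \cite{CT09}.

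\subsection*{Assumptions and terminology}
The absolute value of $K$ is non-trivial. We fix $\varpi\in K$ with $0<|\varpi|<1$ and let $k$ be the residue field of $K^\circ$. A \emph{rigid space} is an adic space locally of finite type over $\Spa(K,K^\circ)$, and $\Sp A=\Spa(A,A^\circ)$. The words point, open, closed and surjective always refer to the adic space. The completed residue field at $x$ is $\sH(x)$.

If $L/K$ is a complete extension, then $T(L)$ denotes the set of $K$-morphisms $\Spa(L,L^\circ)\to T$. We let $T(\Kbar)$ be the union of the $T(L)$ over the finite subextensions of an algebraic closure. A morphism is \emph{locally quasi-finite} if its fibers over $L$-points have dimension zero for all $L$. Products without a subscript are over $K$.

\subsection*{Structure of the article}
In \S\ref{S:stacks} we collect the foundational results that we use. Finite flat groupoids of affinoids are treated in \S\ref{S:affinoid}, and the formal properties of quotients in \S\ref{S:quotients}. In \S\ref{S:slices} we construct quasi-finite presentations and in \S\ref{S:fpr} fixed-point reflecting covers. The main theorem and its consequences are proved in \S\ref{S:main}. The appendix describes finite \'etale covers of germs.

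\section{Groupoids and stacks}\label{S:stacks}

\begin{xpar}[Points]\label{X:points}
We use the following facts from \cite[Ch.~1]{Hub96}. A quasi-compact and quasi-separated rigid space is spectral of finite Krull dimension. The generizations of a point $x$ form a finite chain $\gen(x)$, which is the intersection of the affinoid neighborhoods of $x$. This chain contains a unique point $x^\circ$ of rank one, and $\sH(x)=\sH(x^\circ)$. Morphisms take points of rank one to points of rank one.

The constructible topology of a spectral space is compact. Thus, an open subset that contains the intersection of a filtered family of quasi-compact open subsets contains a member of the family. We refer to this as \emph{compactness}.

Finite morphisms are closed, and $|T_1\times_T T_2|\to |T_1|\times_{|T|}|T_2|$ is always surjective. A locally quasi-finite morphism of affinoids has finite fibers over all points, since a valuation has finitely many extensions to a finite field extension. The dimension of the fiber of a morphism at a given point is unchanged by base change \cite[\S1]{Duc07}.
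\end{xpar}

\begin{xpar}[Formal models]\label{X:formal}
Let $\mathfrak f\colon\fT'\to\fT$ be a morphism of quasi-compact admissible formal $K^\circ$-schemes, with generic fiber $f\colon T'\to T$.
\begin{enumerate}
\item If $f$ is flat, then there is an admissible blow-up $\fT_1\to\fT$ such that the strict transform of $\fT'$ is flat over $\fT_1$ \cite[Thm.~4.1]{BL93b}. The strict transform is the closed formal subscheme of $\fT'\times_\fT\fT_1$ defined by the $\varpi$-torsion.
\item If $\mathfrak f$ is flat modulo $\varpi$, then it is flat modulo all powers of $\varpi$ by the local flatness criterion, and hence flat \cite[Lem.~1.6]{BL93a}.
\item If $\mathfrak f$ is flat, then $f$ is flat and $f(T')=\spe^{-1}\bigl(\mathfrak f(\fT')\bigr)$, cf.\ \cite[Cor.~5.11]{BL93b}.
\end{enumerate}
To see that (iii) holds for all adic points, recall that $|T|$ is the limit of the admissible blow-ups $\fT_1$ and that specialization maps are surjective. If $\spe(x)\in\mathfrak f(\fT')$, then for every $\fT_1$ the admissible model $\fT'\times_\fT\fT_1$ of $T'$ has a point above the specialization of $x$. Compactness of the constructible topology then gives a point of $T'$ above $x$.

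It follows from (i) and (iii) that flat morphisms of rigid spaces are open.
\end{xpar}

\begin{xpar}[Descent]\label{X:descent}
An \emph{fppf covering} is a jointly surjective family of flat morphisms. As flat morphisms are open, an fppf covering of an affinoid is refined by a faithfully flat morphism of affinoids. Rigid spaces are fppf sheaves and coherent sheaves satisfy effective fppf descent; see \cite{BG98} and \cite[Cor.~4.2.5, Thm.~4.2.8]{Con06}. Hence finite morphisms, finite \'etale morphisms and closed immersions satisfy effective descent. Flatness and smoothness can be tested at classical points and are fppf-local on the target. If $T''\to T'$ is flat and surjective and $T''\to T'\to T$ is flat, then $T'\to T$ is flat.
\end{xpar}

A groupoid $s,t\colon R\rr U$ of rigid spaces is flat, finite, etc., if $s$ is, or equivalently if $t$ is. Its \emph{diagonal} is $j=(s,t)\colon R\to U\times U$ and its \emph{stabilizer} is $I=j^{-1}(\Delta_U)$. The \emph{orbit} of $u\in|U|$ is $t(s^{-1}(u))$. The orbits partition $|U|$.

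\begin{definition}
A \emph{rigid stack} is an fppf stack $\stX$ on rigid spaces whose diagonal is representable by rigid spaces and which has a \emph{presentation}, that is, a flat and surjective morphism $U\to\stX$ from a rigid space. We say that $\stX$ has \emph{finite diagonal} if $\stX\to\stX\times\stX$ is finite.
\end{definition}

If $U\to\stX$ is a presentation and $R=U\times_\stX U$, then $\stX=[U/R]$. The space $|\stX|$ is the set of orbits with the quotient topology, and its open subsets correspond to the open substacks. We have $\sO(\stX)=\sO(U)^R$, and morphisms from $\stX$ to a rigid space correspond to invariant morphisms from $U$.

Conversely, let $R\rr U$ be a flat groupoid such that $j$ is finite. By \eqref{X:descent}, the stack $[U/R]$ is a rigid stack with finite diagonal and $U$ is a presentation. It is a sheaf if and only if $j$ is a monomorphism, that is, a closed immersion.

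\section{Finite quotients of affinoid spaces}\label{S:affinoid}

The results of this section are analytic versions of familiar facts about affine schemes. We begin with a standard finiteness criterion, cf.\ \cite[6.3.2]{BGR84}.

\begin{lemma}\label{L:finiteness}
Let $A\to B$ be a homomorphism of affinoid algebras and let $b_1,\dots,b_n\in B^\circ$ define a surjection $A\langle z_1,\dots,z_n\rangle\to B$. Assume that there are monic polynomials $F_i\in A^\circ[z]$ such that every $F_i(b_i)$ is topologically nilpotent. Then $B$ is finite over $A$.
\end{lemma}

\begin{proof}
Choose a ring of definition $A_0\subseteq A$ that contains $K^\circ$ and the coefficients of the $F_i$. The image $B_0$ of $A_0\langle z_1,\dots,z_n\rangle$ is open and bounded in $B$. Thus a power of each $F_i(b_i)$ lies in $\varpi B_0$, and $B_0/\varpi$ is a finite $A_0$-module. As $A_0$ is $\varpi$-adically complete and $B_0$ is $\varpi$-adically separated, $B_0$ is finite over $A_0$.
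\end{proof}

\begin{proposition}\label{P:affinoid}
Let $R=\Sp C\rr U=\Sp B$ be a finite flat groupoid and let $A=B^R$. Then $A$ is an affinoid algebra. With $X=\Sp A$, the following hold.
\begin{enumerate}
\item The morphisms $U\to X$ and $R\to U\times_X U$ are finite and surjective.
\item If $A\to A'$ is a flat homomorphism of affinoid algebras, then $A'$ is the ring of invariants of the pull-back of the groupoid to $\Sp A'$.
\item If $j$ is a monomorphism, then $U\to X$ is flat and $R=U\times_X U$.
\end{enumerate}
\end{proposition}

\begin{proof}
As $s$ and $t$ are finite, the completed tensor products in the groupoid axioms are ordinary tensor products. So $\Spec C\rr\Spec B$ is a finite locally free groupoid of schemes. The rank of $s$ is invariant, and we may assume that it is constant. We use the following from \cite[Exp.~V, Thm.~4.1 and its proof]{SGA3}.
\begin{enumerate}
\item[(a)] For $b\in B$, the characteristic polynomial $F_b$ of $t^*b$ with respect to $s$ has coefficients in $A$, and $F_b(b)=0$.
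\item[(b)] The morphism $\Spec C\to\Spec(B\otimes_A B)$ is surjective.
\item[(c)] If $B\otimes_K B\to C$ is surjective, then $B$ is finite locally free over $A$ and $C=B\otimes_A B$.
\end{enumerate}

Choose $b_1,\dots,b_n\in B^\circ$ that define a surjection $K\langle z_1,\dots,z_n\rangle\to B$. At a classical point, the roots of $F_{b_i}$ are values of $b_i$. The coefficients of the $F_{b_i}$ are therefore power-bounded and define a homomorphism $D\to B$ from a Tate algebra. Its image lies in the closed subalgebra $A$. By Lemma~\ref{L:finiteness}, $B$ is finite over $D$. As $D$ is noetherian, $A$ is finite over $D$. So $A$ is affinoid and $B$ is finite over $A$.

A finite morphism of affinoids that is surjective on prime spectra is surjective, so (i) follows from (b). As $B$ and $C$ are finite over $A$, we have $B\hot_A A'=B\otimes_A A'$ and $C\hot_A A'=C\otimes_A A'$. This gives (ii).

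In (iii), $j$ is a finite monomorphism, hence a closed immersion. The image of $B\otimes_K B$ is thus a dense submodule of the finite $B$-module $C$. Submodules of finite $B$-modules are closed, so (c) applies.
\end{proof}

\begin{lemma}\label{L:invariant-nbhd}
Let $R\rr W$ be a finite flat groupoid of rigid spaces and let $w\in W$ be a point with orbit $\{w\}$. Then $w$ has an invariant affinoid open neighborhood.
\end{lemma}

\begin{proof}
For an open subset $V\subseteq W$, let $V^\sharp=W\setminus s\bigl(t^{-1}(W\setminus V)\bigr)$ be the set of points whose orbit lies in $V$. It is invariant and contained in $V$, and it is open since $s$ is closed. If $w\in V$, then $w\in V^\sharp$.

Choose an affinoid neighborhood $V$ of $w$ over which $s$ has constant rank $m$. Choose a rational subset $V_1$ of $V$ with $w\in V_1\subseteq V^\sharp$, say
\[
V_1=\{v\in V: |g_i(v)|\le |g_0(v)| \text{ for all } i\},
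\]
where $g_0,\dots,g_l\in\sO(V)$ generate the unit ideal. We claim that $V_1^\sharp$ is a rational subset of $V_1$.

The functions $t^*g_i$ are defined on $s^{-1}(V_1)$. Let $\sum_\alpha c_\alpha z^\alpha\in\sO(V_1)[z_0,\dots,z_l]$ be the norm of $\sum_i z_i\,t^*g_i$ along $s$, and let $c$ be the coefficient of $z_0^m$. Let $v\in V_1$ and extend its valuation to an algebraic closure of $\sH(v)$. Let $\rho_1,\dots,\rho_m$ be the geometric points of the fiber of $s$, counted with multiplicity. With the chosen valuation, they give all the points of $s^{-1}(v)$. By Gauss's lemma,
\[
\max_\alpha|c_\alpha(v)|=\prod_{a=1}^m\max_i|g_i(t\rho_a)|\neq 0,
\qquad |c(v)|=\prod_{a=1}^m|g_0(t\rho_a)|.
\]
So the $c_\alpha$ generate the unit ideal, and $v\in V_1^\sharp$ if and only if $|c_\alpha(v)|\le|c(v)|$ for all $\alpha$.
\end{proof}

\section{General remarks on quotients}\label{S:quotients}

\begin{definition}
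Let $\stX$ be a rigid stack. A morphism $\pi\colon\stX\to X$ to a rigid space is a \emph{coarse moduli space} if $\sO_X\to\pi_*\sO_\stX$ is an isomorphism and $|\stX\times_X X'|\to|X'|$ is a homeomorphism for every morphism of rigid spaces $X'\to X$.
\end{definition}

\begin{lemma}\label{L:coarse}
Let $\pi\colon\stX\to X$ be a coarse moduli space.
\begin{enumerate}
\item The morphism $\pi$ is initial among morphisms from $\stX$ to rigid spaces.
\item If $U\to\stX$ is a presentation with groupoid $R$, then $R\to U\times_X U$ is surjective. The set $X(\Kbar)$ is the set of isomorphism classes in $\stX(\Kbar)$.
\item If $\stX$ has finite diagonal, then $X$ is separated.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $g\colon\stX\to Z$ be given and let $Z_1\subseteq Z$ be an affinoid open. Then $g^{-1}(Z_1)=\pi^{-1}(X_1)$ for an open $X_1\subseteq X$. For an affinoid open $X_2\subseteq X_1$, we obtain a $K$-homomorphism $\sO(Z_1)\to\sO(\pi^{-1}X_2)=\sO(X_2)$, which is automatically continuous. It defines the unique factorization of $g$ over $X_2$. These factorizations glue.

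(ii) The projection $\stX\times_X U\to U$ is a homeomorphism, so its tautological section is surjective. The morphism $R\to U\times_X U$ is a base change of this section. The second assertion follows, since a surjective morphism of rigid spaces is surjective on $\Kbar$-points.

(iii) The morphism $\pi\times\pi$ is a composition of two base changes of $\pi$, so it is a homeomorphism. It maps the closed image of $\Delta_\stX$ onto the image of $\Delta_X$. Thus the immersion $\Delta_X$ is closed.
\end{proof}

The quotients that we construct have a more precise property.

\begin{definition}
Let $\pi\colon\stX\to X$ be a morphism to a rigid space. A \emph{finite chart} for $\pi$ is an \'etale morphism $X'\to X$, with $X'$ affinoid, such that $\stX\times_X X'\to X'$ is isomorphic to $[U/R]\to\Sp\sO(U)^R$ for a finite flat groupoid of affinoids $R\rr U$. We say that $\pi$ is a \emph{standard quotient} if the images of the finite charts cover $X$.
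\end{definition}

By Proposition~\ref{P:affinoid}, a stack with a finite flat presentation by an affinoid has a standard quotient.

\begin{proposition}\label{P:standard}
Let $\pi\colon\stX\to X$ be a standard quotient.
\begin{enumerate}
\item Every flat base change of $\pi$ is a standard quotient.
\item The morphism $\pi$ is a coarse moduli space.
\item If $\stX$ is a sheaf, then $\pi$ is an isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) follows from Proposition~\ref{P:affinoid}~(ii). The same result shows that the map of \'etale sheaves $\sO_X\to\pi_*\sO_\stX$ is an isomorphism.

The remaining assertions are \'etale-local on $X$, so we may assume that we are in the situation of Proposition~\ref{P:affinoid}. After any base change, $U\to X$ is still finite and surjective and $R\to U\times_X U$ is still surjective. So $|U|/|R|\to|X|$ is a closed continuous bijection after any base change. This proves (ii). Part (iii) is Proposition~\ref{P:affinoid}~(iii).
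\end{proof}

\begin{lemma}\label{L:gluing}
If $\stX$ is covered by open substacks $\stX_i$ that have standard quotients $\stX_i\to X_i$, then $\stX$ has a standard quotient.
\end{lemma}

\begin{proof}
The substack $\stX_i\cap\stX_l$ is the preimage of an open subspace $X_{il}\subseteq X_i$, which is its standard quotient. By Lemma~\ref{L:coarse}~(i), there are canonical isomorphisms $X_{il}\cong X_{li}$ and they satisfy the cocycle condition. We glue the $X_i$ along them.
\end{proof}

We also need the following known result on free actions of finite groups.

\begin{lemma}[{\cite[Thm.~5.1.1]{CT09}, \cite{Zav24}}]\label{L:free}
Let a finite group $G$ act on a separated rigid space $P$, and assume that the action on $P(\Kbar)$ is free. Then the sheaf $P/G$ is a rigid space and $P\to P/G$ is a $G$-torsor.
\end{lemma}

\begin{proof}
The graphs of the elements of $G$ are closed and pairwise disjoint. Thus $G\times P\to P\times P$ is a closed immersion and $[P/G]$ is a sheaf. Every finite subset of a separated rigid space is contained in an affinoid open \cite[Lem.~1.3.4]{Zav24}. Applying this to an orbit and intersecting the translates, we see that $P$ is covered by $G$-stable affinoid opens. We conclude by Lemma~\ref{L:gluing} and Proposition~\ref{P:standard}~(iii).
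\end{proof}

\section{Quasi-finite presentations}\label{S:slices}

In this section we construct a slice through an arbitrary point of a stack with finite diagonal. The point of the next lemma is that the equations are defined over the smaller field.

\begin{lemma}\label{L:slice}
Let $\kappa/k$ be a field extension, let $D$ be a finitely generated $k$-algebra and let $F$ be a non-empty scheme that is finite over $\Spec(D\otimes_k\kappa)$. Then there are elements $f_1,\dots,f_d\in D$, a monic polynomial $h\in k[z]$ and a point $y\in F$ such that $(f_1,\dots,f_d)\colon F\to\mathbb A^d_\kappa$ is flat and quasi-finite at $y$ and every $h(f_i)$ vanishes at $y$.
\end{lemma}

\begin{proof}
Let $\eta$ be a generic point of $F$. Its residue field is algebraic over the subfield generated by $\kappa$ and the image of $D$. So we can choose $f_1,\dots,f_d\in D$ that give a transcendence basis of this residue field over $\kappa$. Then $F\to\mathbb A^d_\kappa$ takes $\eta$ to the generic point and is flat and quasi-finite on a neighborhood of $\eta$. The image of this neighborhood is open and non-empty.

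Since an algebraic closure of $k$ is infinite, the points of $\mathbb A^d_\kappa$ whose coordinates are algebraic over $k$ are dense. We choose $y$ in the neighborhood above such a point, and $h$ vanishing on its coordinates.
\end{proof}

\begin{proposition}\label{P:slice}
Let $\stX$ be a rigid stack with finite diagonal and let $x\in|\stX|$. Then there are an affinoid $W$ and a flat and locally quasi-finite morphism $W\to\stX$ whose image contains $x$.
\end{proposition}

\begin{proof}
Choose a flat morphism $U=\Sp A\to\stX$ and a point $u\in U$ above $x$. Then $R=U\times_\stX U$ is affinoid, say $R=\Sp C$, with $C$ finite over $A\hot A$.

\emph{Step 1: a flat model of the orbits.}
Choose an admissible model $\fU=\Spf A_0$ of $U$. After multiplication by a power of $\varpi$, a finite set of generators of $C$ over $A\hot A$ is integral over $A_0\hot A_0$. It then generates an $A_0\hot A_0$-subalgebra of $C$ that is finite and torsion-free, hence admissible. This gives a model $\fR$ of $R$ with a \emph{finite} morphism $(s,t)\colon\fR\to\fU\times\fU$.

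By \eqref{X:formal}, there is an admissible blow-up $\fU'\to\fU$ such that the strict transform $\fR'$ of $s\colon\fR\to\fU$ is flat over $\fU'$. As $\fR'$ is closed in $\fU'\times_{\fU,s}\fR$, the morphism
\[
(s,t)\colon\fR'\to\fU'\times\fU
\]
is finite. Let $\tilde u=\spe(u)\in\fU'$, let $\kappa$ be its residue field, and let $F$ be the fiber of $s\colon\fR'\to\fU'$ over $\tilde u$. It contains the specialization of the identity arrow at $u$, and it is finite over $\Spec(A_0\otimes_{K^\circ}\kappa)$.

\emph{Step 2: cutting the orbit.}
Apply Lemma~\ref{L:slice} with $D=A_0\otimes_{K^\circ}k$. Lift the result to elements $f_1,\dots,f_d\in A_0$ and a monic polynomial $h\in K^\circ[z]$. Consider
\[
\phi=(s,t^*f_1,\dots,t^*f_d)\colon\fR'\to\fU'\times\Spf K^\circ\langle z_1,\dots,z_d\rangle.
\]
Modulo $\varpi$, this is a morphism between flat $\fU'$-schemes of finite presentation. Its fiber over $\tilde u$ is flat and quasi-finite at $y$. By the fiberwise criterion for flatness and the openness of the flat and quasi-finite loci \cite[11.3.10, 11.3.1, 13.1.4]{EGA}, there is an affine open neighborhood $\fM\subseteq\fR'$ of $y$ on which $\phi$ is flat and quasi-finite modulo $\varpi$. Then $\phi|_\fM$ is flat by \eqref{X:formal}.

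Let $\fQ\subseteq\Spf K^\circ\langle z_1,\dots,z_d\rangle$ be defined by $h(z_1),\dots,h(z_d)$. It is finite and flat over $K^\circ$. Put
\[
\fN=\fM\cap\phi^{-1}(\fU'\times\fQ).
\]
Then $s\colon\fN\to\fU'$ is flat, it is quasi-finite modulo $\varpi$, and $y\in\fN$. By \eqref{X:formal}, its generic fiber $s\colon N\to U$ is flat, and there is a point $r\in N$ with $s(r)=u$.

The morphism $N\to U$ is also locally quasi-finite. Indeed, an $L$-point of $U$ extends to $\Spf L^\circ\to\fU'$. The pull-back of $\fN$ is quasi-finite over the zero-dimensional local ring $L^\circ/\varpi$ after reduction. It is therefore finite modulo $\varpi$, and so finite over $L^\circ$.

\emph{Step 3: descending to the stack.}
Let $Z\subseteq U$ be the closed subspace defined by $h(f_1),\dots,h(f_d)$. By construction, $N$ is an open subspace of $t^{-1}(Z)=U\times_\stX Z$. The projection $t\colon N\to Z$ is flat, so $Z'=t(N)$ is open in $Z$. We claim that $Z'\to\stX$ is flat and locally quasi-finite.

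Let $T\to\stX$ be a morphism from a rigid space, and denote base change by a subscript. The morphism $N_T\to Z'_T$ is flat and surjective, and its composite with $Z'_T\to T$ equals the flat morphism $N_T\to U_T\to T$. So $Z'_T\to T$ is flat. Moreover, $N_T$ is an open subspace of $U_T\times_T Z'_T$ that surjects onto $Z'_T$ and has fibers of dimension zero over $U_T$. Since fiber dimension at a point is unchanged by base change, $Z'_T\to T$ is locally quasi-finite.

Finally, $t(r)\in Z'$ lies above $x$. We let $W$ be an affinoid neighborhood of $t(r)$ in $Z'$.
\end{proof}

\section{Fixed-point reflecting covers}\label{S:fpr}

The presentation of Proposition~\ref{P:slice} is only quasi-finite. We now factor it, near a given point, through a finite \'etale cover of the stack.

\begin{definition}
A finite \'etale morphism $\stY\to\stX$ is \emph{fixed-point reflecting} if, for every $\xi\colon T\to\stX$, the automorphisms of $\xi$ act trivially on $\stY\times_\stX T$.
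\end{definition}

Equivalently, $\stY\to\stX$ induces isomorphisms on stabilizers. The following lemma takes the place of Zariski's main theorem.

\begin{lemma}\label{L:finite-near-point}
Let $f\colon T'\to T$ be a morphism of affinoids and let $I\subseteq T'$ be a closed subspace that is finite over $T$. Let $x\in T$ be a point such that $f^{-1}(\gen(x))\subseteq|I|$. Then $f$ is finite over a neighborhood of $x$.
\end{lemma}

\begin{proof}
Write $T=\Sp A$ and $T'=\Sp B$, and let $b_1,\dots,b_n\in B^\circ$ define a surjection $A\langle z_1,\dots,z_n\rangle\to B$. As $\sO(I)$ is finite over $A$, the ring $\sO(I)^\circ$ is integral over $A^\circ$ \cite[6.3.4]{BGR84}. So there are monic polynomials $F_i\in A^\circ[z]$ such that $F_i(b_i)$ vanishes on $I$.

The open subset of $T'$ where $|F_i(b_i)|\le|\varpi|$ for all $i$ contains $f^{-1}(\gen(x))$. By compactness, it contains $f^{-1}(T_1)$ for an affinoid neighborhood $T_1$ of $x$. The $F_i(b_i)$ are topologically nilpotent on $f^{-1}(T_1)$, so Lemma~\ref{L:finiteness} applies over $T_1$.
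\end{proof}

\begin{setup}\label{SE:germ}
Let $\stX$ be a rigid stack with finite diagonal, let $p\colon W\to\stX$ be a locally quasi-finite presentation with $W$ affinoid, and fix $w\in W$. Let $R=W\times_\stX W$, let $R_2=R\times_{t,W,s}R$ and let $I\subseteq R$ be the stabilizer. These spaces are affinoid and locally quasi-finite over $W$, and $I\to W$ is finite.

Let $V_\lambda$ run through the affinoid neighborhoods of $w$ and put $\stX_\lambda=p(V_\lambda)$. Let $W_\lambda$, $R_\lambda$, $R_{2,\lambda}$ and $I_\lambda$ be the preimages of $\stX_\lambda$. They are quasi-compact open subspaces, as $W_\lambda=t(s^{-1}V_\lambda)$. We use the subscript $\infty$ for their intersections over all $\lambda$. Since $t$ has finite fibers,
\[
W_\infty=t\bigl(s^{-1}(\gen(w))\bigr).
\]
Thus $W_\infty$, $R_\infty$, $R_{2,\infty}$ and $I_\infty$ are \emph{finite} sets, and they are stable under generization. By compactness, the $W_\lambda$ are cofinal among the open neighborhoods of $W_\infty$, and similarly for the other three spaces. To \emph{shrink} is to pass to a smaller $V_\lambda$.
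\end{setup}

\begin{lemma}\label{L:orbit-cover}
In Setup~\ref{SE:germ}, after shrinking, there is a factorization
\[
W_\lambda\xrightarrow{\ \sigma\ }\stY\longrightarrow\stX_\lambda
\]
of $p$ with the following properties. The morphism $\stY\to\stX_\lambda$ is finite \'etale and fixed-point reflecting. The morphism $\sigma$ is flat, and $R'=W_\lambda\times_\stY W_\lambda$ is an open and closed subgroupoid of $R_\lambda$ with $R'\cap R_\infty\subseteq|I|$.
\end{lemma}

\begin{proof}
We first define the cover over fields. Let $L/K$ be a complete extension and let $\xi\in W(L)$. The fiber $R_\xi$ of $s$ over $\xi$ is a finite $L$-scheme. Let $Z_\xi\subseteq W_L$ be the schematic image of $t\colon R_\xi\to W_L$. Thus $\sO(Z_\xi)$ is the image of $\sO(W)\otimes_K L\to\sO(R_\xi)$. Let $Y_\xi=\pi_0(Z_\xi)$ be the spectrum of the largest \'etale subalgebra of $\sO(Z_\xi)$. We note the following.
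\begin{enumerate}
\item[(a)] The formation of $Z_\xi$ and $Y_\xi$ commutes with extension of $L$.
\item[(b)] For $\rho\in R(L)$, composition with $\rho$ identifies $R_{s\rho}$ and $R_{t\rho}$ over $W_L$. Hence $Z_{s\rho}$ and $Z_{t\rho}$ are \emph{equal} as closed subspaces of $W_L$, and $Y_{s\rho}=Y_{t\rho}$.
\item[(c)] The point $\xi$ lies in $Z_\xi(L)$ and gives a section of $Y_\xi$.
\item[(d)] If $L$ is algebraically closed, then $Z_\xi(L)\to Y_\xi(L)$ is bijective.
\end{enumerate}

Apply this to the tautological $\sH(v)$-points, for the points $v\in W_\infty$ of rank one. By Proposition~\ref{P:germs}, after shrinking, the $Y_\xi$ extend to a finite \'etale cover $Y\to W_\lambda$, and the sections (c) extend to a section $\tau$ of $Y$.

By the same proposition for $R_\infty$, the identifications (b) extend, after shrinking, to an isomorphism $\theta\colon s^*Y\to t^*Y$ over $R_\lambda$. These identifications are induced by equalities of closed subspaces. So $\theta$ satisfies the cocycle condition at the rank one points of $R_{2,\infty}$ and is the identity at the rank one points of $I_\infty$. By the faithfulness in Proposition~\ref{P:germs}, we may shrink so that the cocycle condition holds on $R_{2,\lambda}$ and $\theta$ is the identity on $I_\lambda$.

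Thus $(Y,\theta)$ descends to a finite \'etale cover $\stY\to\stX_\lambda$, and it is fixed-point reflecting because $\theta|_{I_\lambda}$ is the identity. Let $\sigma$ be the composite of the open immersion $\tau\colon W_\lambda\to Y$ and the flat morphism $Y\to\stY$. Then $R'$ is the locus in $R_\lambda$ where the sections $\theta(s^*\tau)$ and $t^*\tau$ of $t^*Y$ agree. This locus is open and closed.

Let $r\in R'\cap R_\infty$. Then $r^\circ\in R'\cap R_\infty$ as well. Represent $r^\circ$ by $\rho\in R(L)$ with $L$ algebraically closed. The points $s\rho$ and $t\rho$ of $Z_{s\rho}(L)$ have the same image in $Y_{s\rho}(L)$, so they are equal by (d). Hence $r^\circ\in I$. As $I$ is closed in $R$, also $r\in I$.
\end{proof}

\begin{proposition}\label{P:cover}
Let $\stX$ be a rigid stack with finite diagonal. Every $x\in|\stX|$ has an open neighborhood $\stX'$ for which there exist:
\begin{enumerate}
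\item a finite \'etale and fixed-point reflecting morphism $\stY\to\stX'$ of constant degree; and
\item an open substack $\stV\subseteq\stY$ that surjects onto $\stX'$ and has a finite flat presentation by an affinoid.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $W\to\stX$ as in Proposition~\ref{P:slice}, replace $\stX$ by its open image, and choose $w\in W$ above $x$. Apply Lemma~\ref{L:orbit-cover}. After shrinking, $\stY\to\stX_\lambda$ has constant degree.

Let $v\in W_\infty$ and let $T\subseteq W_\lambda$ be an affinoid neighborhood of $v$. Then $T'=R'\cap s^{-1}(T)$ is open and closed in the affinoid $s^{-1}(T)$, so it is affinoid. Its closed subspace $I\cap T'$ is finite over $T$. The points of $T'$ above $\gen(v)$ lie in $R'\cap R_\infty$ and hence in $I$. By Lemma~\ref{L:finite-near-point}, $s\colon R'\to W_\lambda$ is finite over a neighborhood of $v$. This holds for every $v\in W_\infty$. So after shrinking, $R'\rr W_\lambda$ is a \emph{finite} flat groupoid.

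Since $R'\cap s^{-1}(w)\subseteq|I|$, the $R'$-orbit of $w$ is $\{w\}$. Lemma~\ref{L:invariant-nbhd} gives an $R'$-invariant affinoid neighborhood $V\subseteq W_\lambda$ of $w$. The open substack $\stV=\sigma(V)$ of $\stY$ equals $[V/R'|_V]$, so $V\to\stV$ is a finite flat presentation. We let $\stX'=p(V)$ and replace $\stY$ by its restriction to $\stX'$.
\end{proof}

\section{Coarse moduli spaces of rigid stacks}\label{S:main}

\begin{theorem}\label{T:main}
Let $\stX$ be a rigid stack with finite diagonal. Then $\stX$ has a standard quotient $\pi\colon\stX\to X$, and $X$ is separated. In particular, $\pi$ is a coarse moduli space and remains one after any flat base change. If $\stX$ is a sheaf, then $\stX$ is a separated rigid space.
\end{theorem}

\begin{proof}
By Lemma~\ref{L:coarse} and Proposition~\ref{P:standard}, it is enough to construct a standard quotient. By Lemma~\ref{L:gluing} this is local on $\stX$. So we may assume that there are $\stV\subseteq\stY\to\stX$ as in Proposition~\ref{P:cover}, with $\stY\to\stX$ of degree $n$.

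Let $G$ be the symmetric group on $n$ letters. Let $\stP\to\stX$ be the $G$-torsor of isomorphisms between $\{1,\dots,n\}$ and the fibers of $\stY$. Evaluation gives finite \'etale morphisms $e_1,\dots,e_n\colon\stP\to\stY$. The open substacks $\stP_i=e_i^{-1}(\stV)$ cover $\stP$, because $\stV\to\stX$ is surjective. Each $\stP_i$ is finite over $\stV$, so it has a finite flat presentation by an affinoid. By Lemma~\ref{L:gluing}, there is a standard quotient $\stP\to P$. As $\stP$ is finite over $\stX$, it has finite diagonal. So $P$ is separated, and $G$ acts on $P$ by Lemma~\ref{L:coarse}~(i).

We claim that $G$ acts freely on $P(\Kbar)$. By Lemma~\ref{L:coarse}~(ii), a point of $P(\Kbar)$ is an isomorphism class of pairs $(\xi,\iota)$, where $\xi\in\stX(\Kbar)$ and $\iota\colon\{1,\dots,n\}\to\stY_\xi(\Kbar)$ is a bijection. If $g\in G$ fixes this class, then there is an automorphism $\alpha$ of $\xi$ with $\alpha\circ\iota=\iota\circ g$. As $\stY\to\stX$ is fixed-point reflecting, $\alpha$ acts trivially on $\stY_\xi$. Hence $g=1$.

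By Lemma~\ref{L:free}, there are a rigid space $X$ and a $G$-torsor $P\to X$. The $G$-invariant morphism $\stP\to P\to X$ descends to $\pi\colon\stX\to X$. The induced morphism
\[
\stP\to\stX\times_X P
\]
is a morphism of $G$-torsors over $\stX$, so it is an isomorphism. Therefore, if $P'\to P$ is a finite chart for $\stP\to P$, then $P'\to X$ is a finite chart for $\pi$. These charts cover $X$.
\end{proof}

\begin{remark}\label{R:groupoid-form}
The first theorem of the introduction follows by taking $\stX=[U/R]$ and letting $q$ be the composite $U\to\stX\to X$. It is surjective and universally open, since $U\to\stX$ is flat and surjective and $\pi$ is a universal homeomorphism. The morphism $R\to U\times_X U$ is finite since $j$ is finite and $U\times_X U$ is closed in $U\times U$. The other assertions are contained in Lemma~\ref{L:coarse} and Theorem~\ref{T:main}.
\end{remark}

\begin{corollary}\label{C:criterion}
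A rigid stack $\stX$ has a coarse moduli space $\pi\colon\stX\to X$ such that $\Delta_\pi\colon\stX\to\stX\times_X\stX$ is finite if and only if $\stX$ is covered by open substacks with finite diagonal. In this case, $\pi$ is a standard quotient.
\end{corollary}

\begin{proof}
If $\Delta_\pi$ is finite, then the preimage of an affinoid open of $X$ has finite diagonal. Conversely, given such a covering, Theorem~\ref{T:main} and Lemma~\ref{L:gluing} give a standard quotient, and $\Delta_\pi$ is finite over each finite chart. The last assertion follows since coarse moduli spaces are unique.
\end{proof}

We can now prove \cite[Conj.~D.3]{Mik26}.

\begin{corollary}\label{C:Mikami}
Let $\mathcal F$ be a sheaf for the \'etale topology on affinoids over $K$. Assume that $\mathcal F$ is separated, that is, its diagonal is representable by closed immersions, and that there is a smooth surjection $U\to\mathcal F$ from a rigid space. Then $\mathcal F$ is representable by a separated rigid space.
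\end{corollary}

\begin{proof}
The equivalence relation $R=U\times_{\mathcal F}U$ is closed in $U\times U$ and smooth over $U$. By Theorem~\ref{T:main}, there is a flat surjection $q\colon U\to X$ onto a separated rigid space with $R=U\times_X U$. The base change of $q$ along itself is smooth, so $q$ is smooth. A smooth surjection of rigid spaces has sections \'etale-locally on the target \cite[App.~B]{Mik26}. Thus both $X$ and $\mathcal F$ are the quotient of $U$ by $R$ in the category of \'etale sheaves.
\end{proof}

\begin{remark}
One could instead call $\mathcal F$ separated if its diagonal is proper and representable by quasi-analytic spaces, the analogues of algebraic spaces used in \cite{EGH,Mik26}. This gives the same sheaves. Indeed, a quasi-analytic space with a monomorphism to an affinoid has closed diagonal, so it is a rigid space by the corollary. Moreover, a proper monomorphism of rigid spaces is finite, hence a closed immersion.
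\end{remark}

\begin{corollary}\label{C:groups}
Let $G$ be a rigid analytic group over $K$.
\begin{enumerate}
\item If $H\subseteq G$ is a closed analytic subgroup, then the fppf sheaf $G/H$ is a separated rigid space and $G\to G/H$ is an $H$-torsor. If $H$ is normal, then $G/H$ is a rigid analytic group.
\item If $G$ acts on a rigid space $U$ and $G\times U\to U\times U$ is finite, then $[U/G]$ has a separated coarse moduli space.
\end{enumerate}
\end{corollary}

\begin{proof}
Every rigid space is flat over $K$, so both action groupoids are flat. In (i), the diagonal $G\times H\to G\times G$ is the base change of $H\subseteq G$ along $(g,g')\mapsto g^{-1}g'$, so it is a closed immersion. Now apply Theorem~\ref{T:main}.
\end{proof}

\begin{corollary}\label{C:descent}
Let $S'\to S$ be a flat and surjective morphism of rigid spaces. Then every descent datum on a separated morphism $X'\to S'$ is effective.
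\end{corollary}

\begin{proof}
The descent datum defines an fppf sheaf $X$ over $S$ with $X\times_S S'=X'$. Representability of $X$ is local on $S$, so we may assume that $S$ is affinoid. The morphism $X\to X\times_S X$ is a closed immersion, since this holds after base change to $S'$. The morphism $X\times_S X\to X\times X$ is a closed immersion as well. So $X$ is a sheaf with finite diagonal and with the presentation $X'\to X$. By Theorem~\ref{T:main}, it is a rigid space.
\end{proof}

Finite charts are algebraic, so local results on algebraic stacks carry over. The following is an example.

\begin{corollary}
Let $\stX$ be a rigid stack with finite diagonal whose stabilizers at classical points are \'etale, as is automatic in characteristic zero. Then, \'etale-locally on its coarse moduli space, $\stX$ is the quotient stack of an affinoid by a finite group. In particular, $\stX$ has an \'etale presentation.
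\end{corollary}

\begin{proof}
We may assume that $\stX=[\Sp B/\Sp C]$ and $X=\Sp A$ as in Proposition~\ref{P:affinoid}. The algebraic stack $\stX^{\mathrm{alg}}=[\Spec B/\Spec C]$ is separated and of finite type over its coarse moduli space $\Spec A$. Its stabilizers at closed points are \'etale, so its diagonal is unramified and it is Deligne--Mumford \cite[Thm.~8.1]{LMB00}. By \cite[Lem.~2.2.3]{AV02}, $\Spec A$ has an \'etale covering by affine schemes $S$ such that $\stX^{\mathrm{alg}}_S\cong[V/\Gamma]$, with $\Gamma$ a finite group and $V$ finite over $S$.

The fiber product $M$ of the two presentations of $\stX^{\mathrm{alg}}_S$ is finite, flat and surjective over both of them, and the isomorphism amounts to an identification of the two groupoids induced on $M$. Relative analytification over $\Sp A$ preserves fiber products, finite flat surjections and \'etale coverings. Hence $\stX\times_X S^{\mathrm{an}}\cong[V^{\mathrm{an}}/\Gamma]$. It remains to cover $S^{\mathrm{an}}$ by affinoids.
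\end{proof}

Finally, we use Mikami's example to show that the hypothesis on the diagonal cannot be replaced by one on the inertia.

\begin{example}[{cf.\ \cite[Ex.~D.1]{Mik26}}]\label{E:disc}
Let the disc of radius $|\varpi|$ act on $U=\Sp K\langle z\rangle$ by translation. The quotient $\stX$ is a rigid stack with trivial inertia, and its diagonal is a quasi-compact open immersion. Suppose that it has a coarse moduli space $X$. Choose a connected affinoid neighborhood $V\subseteq U$ of the Gauss point that maps into an affinoid open $X_1\subseteq X$.

The pull-back of a function on $X_1$ is constant on small discs, so it is constant on $V$ by the identity principle. Thus all of $V(\Kbar)$ maps to one point of $X(\Kbar)$, after we replace $V$ by a geometrically connected neighborhood if necessary. But $V(\Kbar)$ contains two points at distance $1$, and these are not equivalent. This contradicts Lemma~\ref{L:coarse}~(ii).

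Here the proof of Proposition~\ref{P:slice} fails in Step~1: the reduction of an orbit is an affine line that is contracted to a point in the reduction of $U$.
\end{example}

\appendix

\section{Finite \'etale covers of germs}

We write $\FEt$ for the category of finite \'etale covers. For the set of generizations of a single point, the next result is a well-known consequence of Elkik's approximation theorem. We use it in the following form \cite[Prop.~5.4.53]{GR03}: if $\varpi$ is a non-zero-divisor in a ring $\Lambda$ that is henselian along $(\varpi)$, and $\widehat\Lambda$ is the $\varpi$-adic completion, then $\FEt(\Lambda[1/\varpi])\to\FEt(\widehat\Lambda[1/\varpi])$ is an equivalence.

\begin{proposition}\label{P:germs}
Let $T$ be a quasi-compact and quasi-separated rigid space. Let $S\subseteq|T|$ be a finite subset that is stable under generization, and let $S^\circ$ be its set of points of rank one. Then restriction is an equivalence of categories
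\[
\Phi(S):=\varinjlim_{V\supseteq S}\FEt(V)\longrightarrow\prod_{x\in S^\circ}\FEt(\sH(x)),
\]
where the $2$-colimit is over the quasi-compact open neighborhoods of $S$.
\end{proposition}

\begin{proof}
First let $S=\gen(x)$. The affinoid neighborhoods of $x$ are cofinal, so $\Phi(S)=\FEt(\sO_{T,x})$. The ring $\Lambda=\sO^+_{T,x}$ is a filtered colimit of $\varpi$-adically complete rings of definition, so it is henselian along $(\varpi)$. We have $\Lambda[1/\varpi]=\sO_{T,x}$. The kernel of the map from $\Lambda$ onto the valuation ring of the residue field is $\varpi$-divisible. Hence $\widehat\Lambda[1/\varpi]=\sH(x)=\sH(x^\circ)$, and the result quoted above applies.

In general we use induction on the cardinality of $S$, the empty set being trivial. Choose $x\in S$ with no other specialization in $S$. We may assume that $S\neq\gen(x)$. Then $S_1=\gen(x)$ and $S_2=S\setminus\{x\}$ are proper subsets that are stable under generization and cover $S$.

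Let $V_i$ run through the quasi-compact open neighborhoods of $S_i$. The unions $V_1\cup V_2$ are cofinal among the neighborhoods of $S$. By compactness, the intersections $V_1\cap V_2$ are cofinal among the neighborhoods of $S_1\cap S_2$. Finite \'etale covers glue, and filtered $2$-colimits commute with $2$-fiber products. Therefore
\[
\Phi(S)=\Phi(S_1)\times_{\Phi(S_1\cap S_2)}\Phi(S_2).
\]
The target of the restriction functor has the same decomposition, and we conclude by induction.
\end{proof}

\end{document}
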